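\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{Remark}

\newcommand{\lis}{\mathsf{LIS}}
\newcommand{\dm}{\mathsf{DM}}
\newcommand{\pos}{\mathsf{pos}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Hi}{\mathsf{Hi}}
\newcommand{\Lo}{\mathsf{Lo}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title{Optimal Nonadaptive Estimation of the\\ Longest Increasing Subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
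We consider estimating the length of the longest increasing subsequence (LIS) of an array of length $n$ to within $\delta n$, when all queries must be chosen before any entry is seen. Newman and Varma proved that this takes $(\log n)^{\Omega(\log(1/\delta))}$ queries. The polylogarithmic algorithm of Saks and Seshadhri is adaptive, and the lower bound has had no matching algorithm.

We close this gap with a nonadaptive algorithm whose query complexity and running time are $(\log n/\delta)^{O(\log(1/\delta))}$. Hence, for every sufficiently small constant $\delta$, the nonadaptive query complexity of LIS estimation, or equivalently of tolerant monotonicity testing on the line, is $(\log n)^{\Theta(\log(1/\delta))}$. We also obtain a nonadaptive $1+\tau$ approximation of the distance to monotonicity, in which the exponent of $\log n$ is the optimal $O(\log(1/\tau))$.

We start from the Savitch-style recursion over a few candidate breakpoints that Cheng, Jin, Li and Zheng used to save space, and use it to save queries. Two new ingredients make this possible. The first is a recurrence for LIS in which all but one of the subproblems of a block are, on average, substantially easier than their parent. The second is a sampling step that shrinks the error of an upper bound for such a recurrence by a constant factor, regardless of the height of the recursion tree.
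\end{abstract}

\section{Introduction}

How close an array is to being sorted is one of the oldest questions in the study of sublinear algorithms. For an array $x=(x_1,\dots,x_n)$ over a totally ordered set, it is measured by two complementary quantities.
\begin{description}
\item[Longest increasing subsequence:] $\lis(x)$ is the largest number of entries that increase from left to right.
\item[Distance to monotonicity:] $\dm(x)=n-\lis(x)$ is the least number of entries whose removal leaves an increasing array.
\end{description}
Both can be computed exactly in $O(n\log n)$ time. We ask how few entries must be read to estimate them. An algorithm is \emph{nonadaptive} if the positions it reads depend only on its parameters and its random choices. Such an algorithm needs a single round of access to the data, and its sample can be collected while the entries arrive, or change, in any order.

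For constant $\delta$, distinguishing sorted arrays from those with $\dm(x)\ge\delta n$ takes $\Theta(\log n)$ queries, with or without adaptivity \cite{EKK00,Fis04}. Estimation is harder. Parnas, Ron and Rubinfeld \cite{PRR06} and Ailon et al.\ \cite{ACCL07} approximate $\dm(x)$ within a factor arbitrarily close to $2$, which determines $\lis(x)$ only to within about $n/2$. Saks and Seshadhri \cite{SS17} achieved additive error $\delta n$ in time $(1/\delta)^{O(1/\delta)}(\log n)^{O(1)}$. Their algorithm is adaptive: it searches for points at which the array can be split, and recurses on the pieces it finds.

Newman and Varma \cite{NV21} showed that adaptivity really helps. They proved that for every constant $\delta$, a nonadaptive algorithm with additive error $\delta n$ must make $(\log n)^{\Omega(\log(1/\delta))}$ queries. The published nonadaptive algorithms are far from this bound. Additive error $\delta n$ is achieved in \cite{NV21} with $\tilde O(r/\delta^3)$ queries if the array has $r$ distinct values, which says nothing about permutations. When $\lis(x)\ge\lambda n$, Rubinstein et al.\ \cite{RSSS19} obtain an $O(1/\lambda^3)$ approximation with $\tilde O(\sqrt n\,\mathsf{poly}(1/\lambda))$ queries, and \cite{NV21} improves the factor to $O(1/\lambda)$. For $\lambda=o(1)$, Andoni et al.\ \cite{ANSS22} obtain a $1/\lambda^{o(1)}$ approximation with $n^{o(1)}/\lambda$ queries. None of these factors tends to $1$. Thus it has been open whether the cost of giving up adaptivity is only a larger power of $\log n$, and if so, which power.

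We answer both questions.

\begin{theorem}\label{thm:lis}
There is a nonadaptive randomized algorithm that, given query access to an array $x$ of length $n$ and a parameter $\delta\in(0,\frac12]$, estimates $\lis(x)$ to within $\delta n$ with probability at least $4/5$. Its query complexity and running time are
$\left(\frac{\log n}{\delta}\right)^{O(\log(1/\delta))}$.
\end{theorem}

Together with the lower bound quoted above \cite[Theorem 1.1]{NV21}, this determines the exponent up to a constant factor.

\begin{corollary}\label{cor:tight}
For every sufficiently small constant $\delta>0$, the nonadaptive query complexity of estimating $\lis(x)$ to within $\delta n$ is $(\log n)^{\Theta(\log(1/\delta))}$.
\end{corollary}

The same bound holds for nonadaptive tolerant testing of monotonicity with gap $\delta$, since that task is equivalent to additive estimation \cite{PRR06,NV21}. For a nearly sorted array one wants an error that is small compared with $\dm(x)$. Theorem~\ref{thm:lis} gives this only with an exponent that grows as $\dm(x)/n$ shrinks. Our second result removes that dependence.

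\begin{theorem}\label{thm:dm}
There is a nonadaptive randomized algorithm that, given query access to an array $x$ of length $n$ and parameters $\tau,\alpha\in(0,\frac12]$, estimates $\dm(x)$ to within $\tau\,\dm(x)+\alpha n$ with probability at least $3/4$. Its query complexity and running time are
$\alpha^{-O(1)}\left(\frac{\log n}{\tau}\right)^{O(\log(1/\tau))}$.
\end{theorem}

If $\dm(x)\ge\varepsilon n$, the choice $\alpha=\tau\varepsilon$ gives a $1\pm2\tau$ approximation at a cost that is a fixed polynomial in $1/\varepsilon$. The adaptive algorithm of \cite{SS17} for this task takes time $(1/(\varepsilon\tau))^{O(1/\tau)}(\log n)^{O(1)}$. The choice $\alpha=\tau$ shows, again by \cite{NV21}, that our exponent of $\log n$ is optimal up to a constant factor.

\begin{remark}
Our algorithms only compare entries, and they work for non-decreasing subsequences as well. We have made no attempt to optimize the constants in the exponents, which are large.
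\end{remark}

\paragraph{Related work.}
Our recursion follows the space efficient algorithms of Cheng, Jin, Li and Zheng \cite{CJLZ20}, which are in turn modeled on Savitch's theorem \cite{Sav70}. Candidate ranges with sampled endpoints appear in \cite{RSSS19,ANSS22}. The principle that an approximation improves when a split discards many points is due to \cite{SS17}, and bounding $\dm(x)$ by disjoint inversions is standard in monotonicity testing. We use random shifts of positions as in Arora \cite{Aro98}, and of scales as in Baker \cite{Bak94}. Computing upper bounds for stopping problems from sample paths goes back to Rogers \cite{Rog02} and to Haugh and Kogan \cite{HK04}. Iterative versions were given in \cite{GC18,CMLY20,AAIKS26}. In particular, Goldberg and Chen \cite{GC18} reach error $O(1/k)$ with $k$ nested iterations. We need geometric convergence, and we need it when the stopping decisions of sibling nodes are coupled. Lemma~\ref{lem:improve} provides both.

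\subsection{Technical Overview}

The algorithms of \cite{CJLZ20} cut the input into $b$ blocks and allow each block only a few candidate breakpoints. A dynamic program then combines the values of the candidates, each of which is recomputed by a recursive call when it is needed. The recursion has depth $\log_b n$ and visits every block, so it uses little space but reads the whole input.

A recursion of this kind is naturally nonadaptive, because all candidates of a block can share the same queries. To make it sublinear we must cut its depth to $O(\log(1/\delta))$. Sampling a few blocks at each level does not work: taking a maximum of noisy estimates creates a bias, and the bias accumulates over the levels. We proceed in two steps.

\subsubsection{A Recurrence for LIS}

View the array as a set of points in the plane. Through any box we draw a monotone staircase, its \emph{spine}, by repeated bisection. At each midpoint we choose the height that cuts off equally many points on the upper left and on the lower right. No increasing subsequence uses points from both of these sets. Hence an increasing sequence of boxes that avoid the spine contains at most about half of the points.

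In our recurrence, a block either \emph{continues} with the range of values given by the spine, or is \emph{released} with some other candidate range and receives a new spine. To see that this loses little, follow an optimal subsequence down the scales. Where it is very close to the spine, compared with the block length, we move it onto the spine and continue. Where it is very far, we release the block, which then avoids the spine. Intermediate distances are rare once positions and scales are randomly shifted. A potential function therefore drops by a constant factor with each generation of releases, and $O(\log(1/\delta))$ generations suffice.

\subsubsection{Solving the Recurrence}

Within one generation, each block has only one way to continue. This makes the recurrence an optimal stopping problem on a tree, although the tree has height up to $\log n$ and the decisions of siblings are coupled.

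We maintain an upper bound $U$ that dominates the right-hand side of the recurrence. Suppose its error is at most $\eta$. We tentatively lower $U$ by $\eta/16$ everywhere and walk down a random path. At each node the walk may \emph{object}, with a probability proportional to the amount by which the lowered bound violates the recurrence. It may also \emph{approve}, with a probability proportional to the slack. We then lower $U$ at the starting node only if objections are unlikely. The new function is again a valid upper bound, and its error is at most $\frac{31}{32}\eta$. One such round calls the previous round $\mathsf{poly}(\log n/\delta)$ times. All generations can be improved simultaneously, so $O(\log(1/\delta))$ rounds are enough in total.

\subsubsection{Distance to Monotonicity}

About $2\,\dm(x)$ points at most lie off the spine of the whole array. An optimal subsequence leaves the spine only where such points are dense. We cover these places by zones of total length about $\dm(x)/\tau$ and run the additive algorithm with error $O(\tau^2)$ on a sample of the zones.

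\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:rec} defines the recurrence and shows that it approximates LIS. Section~\ref{sec:alg} solves it and proves Theorem~\ref{thm:lis}. Theorem~\ref{thm:dm} is proved in Section~\ref{sec:dm}, and Section~\ref{sec:disc} lists open problems.

\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $n\ge2$, and $H=\lceil\log n\rceil$. A comparison, or a uniform draw from an interval, takes unit time. We assume that the entries are distinct. This is without loss of generality: replace $x_i$ by the pair $(x_i,-i)$ for increasing subsequences, or by $(x_i,i)$ for non-decreasing ones, and order the pairs lexicographically.

\paragraph{Boxes.}
An \emph{interval} is a set of positions $C=(s,t]=\{s+1,\dots,t\}$ with $0\le s<t\le n$. Its \emph{endpoints} are $s$ and $t$. A \emph{box} is a pair $X=(I,(y,y'])$, where $I$ is an interval and $y\le y'$ belong to $\{x_1,\dots,x_n,\pm\infty\}$. We call $(y,y']$ its \emph{range}. Its \emph{points} are the positions $i\in I$ with $y<x_i\le y'$. We write $|X|$ for their number and $\lis(X)$ for the length of the longest increasing subsequence among them. The whole array is the box $((0,n],(-\infty,\infty])$.

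\paragraph{Samples.}
Let $\xi\in(0,1)$ and $m=\lceil2\xi^{-2}\ln(40n^2)\rceil$. Every interval $C$ has its own multiset $\cR(C)$ of $m$ independent uniform positions in $C$. The entries at these positions are the \emph{sampled values} of $C$. We estimate the number of entries of $C$ in an interval $J$ of values by $|C|/m$ times the number of sampled values in $J$. The samples are \emph{$\xi$-accurate} if this estimate errs by at most $\xi|C|$ for all $C$ and $J$.

The Dvoretzky--Kiefer--Wolfowitz inequality \cite{Mas90} states that the empirical distribution function of $m$ independent draws differs somewhere from the true one by more than $z$ with probability at most $2e^{-2mz^2}$. Taking $z=\xi/2$ and a union bound over $C$ shows that the samples are $\xi$-accurate with probability at least $19/20$. We also use Hoeffding's inequality, which gives the same bound $2e^{-2mz^2}$ for the deviation of an average of $m$ independent variables in $[0,1]$.

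For the analysis we regard all random objects as drawn in advance. The algorithms draw each one when it is first needed and then store it.

\section{A Recurrence for Longest Increasing Subsequence}\label{sec:rec}

\subsection{The Spine of a Box}

Let $X=(I,(y,y'])$ with $I=(s_0,t_0]$. The \emph{spine} of $X$ is a non-decreasing function $\Gamma=\Gamma_X$ on $\{s_0,\dots,t_0\}$ with $\Gamma(s_0)=y$ and $\Gamma(t_0)=y'$. We define it by bisecting $I$.

Suppose $v=(s,t]$ has length at least $2$ and $\Gamma(s),\Gamma(t)$ are known. Let $u=\lfloor(s+t)/2\rfloor$. For $\Gamma(s)\le z\le\Gamma(t)$, put
\[
\Hi_v(z)=\{i\in(s,u]: z<x_i\le\Gamma(t)\},\qquad
\Lo_v(z)=\{i\in(u,t]:\Gamma(s)<x_i\le z\}.
\]
The candidates for $\Gamma(u)$ are $\Gamma(s)$ and those sampled values of $(s,u]$ and $(u,t]$ that lie in $(\Gamma(s),\Gamma(t)]$. We choose the least candidate $z$ that minimizes the absolute difference between the estimates of $|\Hi_v(z)|$ and $|\Lo_v(z)|$. We abbreviate the two resulting sets by $\Hi_v$ and $\Lo_v$, and continue on $(s,u]$ and $(u,t]$.

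Computing one value $\Gamma(t)$ takes $\mathsf{poly}(m,H)$ time. It uses the samples of at most $2H$ intervals, which depend only on $I$ and $t$.

For an interval $C=(s,t]\subseteq I$, let $X[C]$ be the box $(C,(\Gamma(s),\Gamma(t)])$. Thus $X[I]=X$. A point $i$ is \emph{on the spine} if $\Gamma(i-1)<x_i\le\Gamma(i)$. Each bisection step removes exactly $\Hi_v\cup\Lo_v$ from $X[v]$, so the sets $\Hi_v,\Lo_v$ partition the remaining points of $X$. A point $i\in\Hi_v$ has $x_i>\Gamma(i)$, and a point $i\in\Lo_v$ has $x_i\le\Gamma(i-1)$. Every point of $\Hi_v$ precedes every point of $\Lo_v$ and has a larger value.

\begin{lemma}\label{lem:balance}
If the samples are $\xi$-accurate, then $\sum_v\bigl||\Hi_v|-|\Lo_v|\bigr|\le2\xi H|I|$.
\end{lemma}

\begin{proof}
As $z$ increases from $\Gamma(s)$ to $\Gamma(t)$, the difference $|\Hi_v(z)|-|\Lo_v(z)|$ moves from a nonnegative to a nonpositive value in steps of one. So it vanishes at some $z^*$. The estimated difference is always within $\xi|v|$ of the true one, and it does not change when $z^*$ is rounded down to a candidate. Hence the estimated difference at $\Gamma(u)$ is at most $\xi|v|$ in absolute value, and the true difference is at most $2\xi|v|$. The bisection has at most $H$ levels, so $\sum_v|v|\le H|I|$.
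\end{proof}

A box $((s,t],(z,z'])$ contained in $X$ is \emph{above} the spine if $z\ge\Gamma(t)$, and \emph{below} it if $z'\le\Gamma(s)$. In either case it \emph{avoids} the spine.

\begin{lemma}\label{lem:half}
Suppose the samples are $\xi$-accurate. Let $Y_1,\dots,Y_q$ be boxes contained in $X$ that avoid the spine. Assume that for $j<j'$, every point of $Y_j$ precedes every point of $Y_{j'}$ and has a smaller value. Then $\sum_j|Y_j|\le|X|/2+\xi H|I|$.
\end{lemma}

\begin{proof}
The points of a box above the spine lie in sets $\Hi_v$, and those of a box below it lie in sets $\Lo_v$. Suppose $\bigcup_jY_j$ met both $\Hi_v$ and $\Lo_v$ for some $v$. The two points form a decreasing pair, so they would lie in the same box, which is impossible. Hence $\sum_j|Y_j|\le\sum_v\max(|\Hi_v|,|\Lo_v|)$. The maximum of two numbers is half their sum plus half their absolute difference, so Lemma~\ref{lem:balance} finishes the proof.
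\end{proof}

\subsection{The Recurrence}

Fix $\delta$. Let $K$ be the least integer with $(5/6)^K\le\delta/40$. Let $1/\xi$ be the least power of two with $8K\sqrt{\xi H}\le\delta/40$. Put
\[
h=400\log(256/\xi),\qquad b=2^h .
\]
Then $K=O(\log(1/\delta))$, $\xi H\le1$ and $b\ge1/\xi$. Both $b$ and $m$ are $(H/\delta)^{O(1)}$.

\paragraph{Grids.}
For each $k\in\{1,\dots,K\}$, independently choose uniform $o_k\in\{0,\dots,h-1\}$ and $\sigma_k\in\{0,\dots,2^H-1\}$. The \emph{sizes} of grid $k$ are the numbers $2^{o_k}b^j$ with $j\ge1$. Its \emph{cells} of size $\ell$ are the intervals of length $\ell$ whose endpoints are congruent to $\sigma_k$ modulo $\ell$.

An interval $C$ is \emph{short} if $|C|<b^3$, and \emph{long} otherwise. For a long $C$, let $\ell$ be the largest size with $\ell\le|C|/b$. It exists because the smallest size is below $b^2$. The \emph{blocks} of $C$ in grid $k$ are the cells of size $\ell$ contained in $C$. There are fewer than $b^2$ of them, each has length at least $b$, and they cover all but at most $2|C|/b$ positions of $C$. If $C$ is itself a cell, its blocks partition it.

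Let $\cT_k(I)$ be the tree with root $I$ in which the children of a long interval are its blocks, and short intervals are leaves. Its height is at most $H$.

\begin{definition}\label{def:action}
Let $X$ be a box on the interval $I$, and let $C=(s,t]$ be a long interval of $\cT_k(I)$. An \emph{action} at $C$ does one of three things with each block $C'$ of $C$.
\begin{enumerate}
\item It \emph{skips} $C'$.
\item It \emph{continues} on $C'$, and assigns to it the range of $X[C']$.
\item It \emph{releases} the box $(C',(z,z'])$, and assigns to $C'$ the range $(z,z']$. Here $z\le z'$ are sampled values of $C'$.
\end{enumerate}
The assigned ranges $(z_1,z'_1],(z_2,z'_2],\dots$, listed from left to right, must satisfy
\[\Gamma_X(s)\le z_1\le z_1'\le z_2\le z'_2\le\dots\le\Gamma_X(t).\]
\end{definition}

Set $V_0(Y)=0$ for every box $Y$. For $k\ge1$ and $C\in\cT_k(I)$, set $V_k(X,C)=\lis(X[C])$ if $C$ is short. Otherwise set
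\begin{equation}\label{eq:rec}
V_k(X,C)=\max_{\text{actions at }C}\Biggl(\sum_{C'\text{ continued}}V_k(X,C')+\sum_{Y\text{ released}}V_{k-1}(Y)\Biggr).
\end{equation}
Finally let $V_k(X)=V_k(X,I)$. The assigned ranges are in increasing order, so induction gives $0\le V_k(X,C)\le\lis(X[C])$.

\begin{lemma}\label{lem:structure}
Fix $\xi$-accurate samples. For every box $X$ on an interval $I$ and every $0\le k\le K$,
\[
\E\,V_k(X)\ \ge\ \lis(X)-(5/6)^k\sqrt{|I|\,|X|}-8k\sqrt{\xi H}\,|I|,
\]
where the expectation is over grids $1,\dots,k$.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=0$ holds because $\lis(X)\le|X|\le|I|$. For $k\ge1$ we may assume that $I=(s_0,t_0]$ is long.

Fix a longest increasing subsequence $\pi$ of $X$. For $s_0\le t\le t_0$ define
\[
\pos(t)=|\{i\in\pi:i\le t\}|,\qquad
\val(t)=|\{i\in\pi:x_i\le\Gamma(t)\}|,\qquad
d(t)=\pos(t)-\val(t).
\]
These functions do not depend on the grids, and $d(s_0)=d(t_0)=0$. A point $i\in\pi$ \emph{conflicts} with $t$ if exactly one of $i\le t$ and $x_i\le\Gamma(t)$ holds. Each of these two conditions selects a prefix of $\pi$, so exactly $|d(t)|$ points conflict with $t$.

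\emph{Choosing the actions.}
Declare $I$ \emph{active}. A block $(s,t]$ of a long active interval is \emph{active} if $|d(s)|$ and $|d(t)|$ are both at most $\xi(t-s)$. Otherwise it is \emph{free}. The free cells and the short active cells partition the union of the blocks of $I$.

Obtain $\pi'$ from $\pi$ by deleting the points outside the blocks of $I$, and the points that conflict with an endpoint of an active cell. Active cells of one size are disjoint, and at most $H$ sizes occur. So we delete at most $(2/b+2\xi H)|I|$ points. For every active $C$, the points of $\pi'\cap C$ lie in $X[C]$.

We continue on all active cells. For a free cell $C$, consider the sampled values of $C$ that lie between the least and the greatest value of $\pi'\cap C$, inclusive. If there are none, or if $\pi'\cap C$ is empty, we skip $C$. Otherwise, let $z$ and $z'$ be the least and the greatest of them, and release $Y_C=(C,(z,z'])$. Apart from the entry $z$ itself, the points of $\pi'\cap C$ that we lose lie in at most two value intervals containing no sampled value of $C$. So we lose at most $2\xi|C|+1\le3\xi|C|$ points.

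These are legal actions. The released ranges are in increasing order because $\pi'$ is increasing. They are in the correct order relative to the continued ranges and to the parent's range, because no point of $\pi'$ conflicts with an endpoint of an active interval. Unrolling \eqref{eq:rec}, and using $2/b+2\xi H+3\xi\le7\xi H$, we get
\begin{equation}\label{eq:unroll}
\lis(X)-V_k(X)\le7\xi H|I|+\sum_C\bigl(\lis(Y_C)-V_{k-1}(Y_C)\bigr),
\end{equation}
where the sum is over the released boxes.

\begin{claim}\label{cl:potential}
Taking the expectation over grid $k$,
\[\E\sum_C\sqrt{|C|\,|Y_C|}\le\tfrac56\sqrt{|I|\,|X|}+\sqrt{\xi H}\,|I|.\]
\end{claim}

\begin{proof}
We divide the free cells $C=(s,t]$ that carry a released box into three types. Write $\ell=t-s$.

\emph{Type 1: $d(t)\ge\ell$ or $d(s)\le-\ell$.}
If $d(t)\ge\ell$, then $\val(t)\le\pos(t)-\ell\le\pos(s)$. So all values of $\pi\cap C$ exceed $\Gamma(t)$, and $Y_C$ is above the spine. If $d(s)\le-\ell$, then $\pos(t)\le\pos(s)+\ell\le\val(s)$, and $Y_C$ is below the spine. By Cauchy--Schwarz and Lemma~\ref{lem:half}, the cells of this type contribute at most
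\[\sqrt{|I|\,(|X|/2+\xi H|I|)}\le\sqrt{|I|\,|X|/2}+\sqrt{\xi H}\,|I|.\]

\emph{Type 2: not of type 1, and $|d|>256\ell$ at some endpoint.}
Since $d(t)<\ell$ and $d(s)>-\ell$, we have $d(s)>256\ell$ or $d(t)<-256\ell$. In both cases $\val(t)-\val(s)\ge d(s)-d(t)>255\ell$. The free cells are disjoint, and $\val$ is non-decreasing with total increase at most $|I|$. So the cells of this type have total length at most $|I|/255$.

\emph{Type 3: all others.}
Since $C$ is free, it has an endpoint $u$ with $\xi\ell<|d(u)|\le256\ell$. Fix one of the at most $|I|$ values $u$ with $d(u)\ne0$. At most $\log(256/\xi)$ powers of two $\ell\le n$ satisfy this inequality. Each of them is a size of grid $k$ with probability at most $1/h$. Independently of that, $u\equiv\sigma_k\pmod\ell$ with probability $1/\ell$. If both events occur, $u$ is an endpoint of at most two cells of length $\ell$. So the expected total length of the cells of this type is at most $2|I|\log(256/\xi)/h=|I|/200$.

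Let $L$ be the total length of the cells of types 2 and 3. Then $\E L\le|I|/100$. Their boxes are disjoint and contained in $X$. By Cauchy--Schwarz and Jensen's inequality, their expected contribution is at most $\E\sqrt{L|X|}\le\frac1{10}\sqrt{|I|\,|X|}$. The claim follows from $1/\sqrt2+1/10<5/6$.
\end{proof}

The boxes $Y_C$ depend only on grid $k$, while $V_{k-1}$ depends only on the earlier grids. So we may apply the induction hypothesis to each term of \eqref{eq:unroll}. With Claim~\ref{cl:potential} and $\sum_C|C|\le|I|$, this gives
\[
\lis(X)-\E\,V_k(X)\le7\xi H|I|+(5/6)^k\sqrt{|I|\,|X|}+\sqrt{\xi H}\,|I|+8(k-1)\sqrt{\xi H}\,|I|.
\]
Since $\xi H\le\sqrt{\xi H}$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:structure}
For every box $X$ on an interval $I$, with probability at least $17/20$ we have
$\lis(X)-\delta|I|/2\le V_K(X)\le\lis(X)$.
\end{corollary}

\begin{proof}
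The samples are accurate with probability at least $19/20$. In that case the nonnegative variable $\lis(X)-V_K(X)$ has expectation at most $\delta|I|/20$, by the choice of $K$ and $\xi$. By Markov's inequality it exceeds $\delta|I|/2$ with probability at most $1/10$.
\end{proof}

\section{Nonadaptive Algorithm for LIS}\label{sec:alg}

\subsection{Improving an Upper Bound}

This subsection does not depend on the array, so we state it abstractly.

\begin{definition}
A \emph{stopping tree} is a finite rooted tree with the following data. Each non-root node $v'$ has a weight $w_{v'}\ge0$, and the weights of the children of any node sum to at most $1$. Each node has a finite nonempty set of actions. An action $a$ at $v$ has a real reward $\rho_a$ and a set $S_a$ of children of $v$. For a real function $u$ on the nodes, define
\[
(Fu)(v)=\max_{a\text{ at }v}\Bigl(\rho_a+\sum_{v'\in S_a}w_{v'}u(v')\Bigr),\qquad
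(Mu)(v)=\sum_{v'\text{ child of }v}w_{v'}u(v').
\]
The \emph{value} $W$ is the unique function with $FW=W$. A function $U$ is a \emph{supersolution} if $FU\le U$.
\end{definition}

The operator $F$ is monotone. Hence the minimum of two supersolutions is a supersolution, and induction from the leaves shows that every supersolution is at least $W$. Also, $F(u+u')\le Fu+Mu'$ whenever $u'\ge0$.

For $\kappa\in[-1,1]$ and $q\in[0,1]$, let
\[
\Psi(\kappa,q)=\begin{cases}\kappa+(1-\kappa)q&\text{if }\kappa\ge0,\\(1+\kappa)q&\text{if }\kappa<0.\end{cases}
\]
For other real $\kappa$, first truncate $\kappa$ to $[-1,1]$. Then $\Psi$ takes values in $[0,1]$ and is affine in $q$. Given a function $U$ and a number $\eta>0$, put $\theta=\eta/16$ and define
\begin{equation}\label{eq:update}
\kappa=\frac{F(U-\theta)-(U-\theta)}{\theta},\qquad
p(v)=\Psi\bigl(\kappa(v),(Mp)(v)\bigr),\qquad
U^*=U-\theta\max(0,1-2p).
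\end{equation}
The function $p$ is determined from the leaves upward. It is the probability that the walk described in the overview ends with an objection.

\begin{lemma}\label{lem:improve}
If $U$ is a supersolution with $U\le W+\eta$, then $U^*$ is a supersolution with $U^*\le W+\frac{31}{32}\eta$.
\end{lemma}

\begin{proof}
Scale so that $\eta=1$ and $\theta=1/16$. Fix a node $v$, and write $\kappa=\kappa(v)$ and $q=(Mp)(v)$. For an action $a$ at $v$, let
\[
f_a=1-\sum_{v'\in S_a}w_{v'}\in[0,1],\qquad
c_a=U(v)-\rho_a-\sum_{v'\in S_a}w_{v'}U(v')\ge0.
\]
Then $\theta\kappa=\max_a(\theta f_a-c_a)$. In particular $\kappa\le1$.

\emph{$U^*$ is a supersolution.}
If $p(v)\ge1/2$, then $(FU^*)(v)\le(FU)(v)\le U(v)=U^*(v)$. So assume $p(v)<1/2$. Write $U^*=U-\theta+u$ with $u=\theta\min(1,2p)\ge0$, and let $\bar u=(Mu)(v)$. Then $\bar u\le\theta\min(1,2q)$ and
\[(FU^*)(v)\le U(v)-\theta+\theta\kappa+\bar u.\]
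It suffices to show that $\theta\kappa+\bar u\le2\theta p(v)$.
\begin{itemize}
\item If $\kappa\ge0$, then $q\le p(v)<1/2$, and $2\theta p(v)=2\theta q+2\theta\kappa(1-q)\ge\bar u+\theta\kappa$.
\item If $-1\le\kappa<0$, then $2\theta p(v)=(1+\kappa)2\theta q\ge(1+\kappa)\bar u\ge\bar u+\theta\kappa$.
\item If $\kappa<-1$, then $\theta\kappa+\bar u\le0$.
\end{itemize}

\emph{The error shrinks.}
Let $g=1-(U-W)$, which takes values in $[0,1]$. We prove by induction from the leaves that
\begin{equation}\label{eq:pbound}
p\le2\theta+2g.
\end{equation}
Let $\mu=(M\min(g,\frac12))(v)$ and $\Delta=g(v)-\mu$. For every action $a$ we have $W(v)\ge\rho_a+\sum_{v'\in S_a}w_{v'}W(v')$. Therefore
\[
c_a\ge f_a-g(v)+\sum_{v'\in S_a}w_{v'}g(v')\ge f_a-g(v)+\mu-\frac{f_a}2=\frac{f_a}2-\Delta.
\]
The second inequality holds because the children outside $S_a$ have total weight at most $f_a$. Now let $a$ attain the maximum in $\theta\kappa=\max_a(\theta f_a-c_a)$. Eliminating first $f_a$ and then $c_a$ gives
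\[
\theta\kappa\le2\theta(c_a+\Delta)-c_a\le2\theta\Delta
\qquad\text{and}\qquad
\theta\kappa\le\theta f_a-\frac{f_a}2+\Delta\le\Delta.
\]
At the children of $v$, the induction hypothesis and $p\le1$ give $p\le2\theta+2\min(g,\frac12)$. Hence
\[q\le2\theta+2\mu=2\theta+2g(v)-2\Delta.\]
\begin{itemize}
\item If $\kappa\ge0$, then $p(v)\le\kappa+q\le2\Delta+q\le2\theta+2g(v)$.
\item If $-1\le\kappa<0$, then $-\Delta\le\theta|\kappa|$. So $p(v)\le(1-|\kappa|)\bigl(2\theta(1+|\kappa|)+2g(v)\bigr)\le2\theta+2g(v)$.
\item If $\kappa<-1$, then $p(v)=0$.
\end{itemize}
This proves \eqref{eq:pbound}.

Finally, if $g(v)\ge1/16$, then $U^*(v)\le U(v)\le W(v)+15/16$. If $g(v)<1/16$, then $p(v)\le1/4$ by \eqref{eq:pbound}. In that case $U^*(v)\le U(v)-1/32\le W(v)+31/32$.
\end{proof}

The algorithm will only have estimates of $p$. A small additive correction preserves the supersolution property. Let $\beta=1/(80H)$. Let $\lambda$ be a function from the nodes to $\{0,\dots,H\}$ with $\lambda(v')\le\lambda(v)-1$ whenever $v'$ is a child of $v$.

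\begin{lemma}\label{lem:robust}
In the setting of Lemma~\ref{lem:improve}, suppose that $|\hat p-p|\le\beta$ at every node. Then
\[
U'=\min\bigl\{U,\ U-\theta\max(0,1-2\hat p)+4\theta\beta(\lambda+1)\bigr\}
\]
is a supersolution, and $U'\le W+\frac{125}{128}\eta$.
\end{lemma}

\begin{proof}
Let $\tilde U$ be the second argument of the minimum. It differs from $U^*+4\theta\beta(\lambda+1)$ by at most $2\theta\beta$. So at every child $v'$ of $v$ we have $\tilde U(v')\le U^*(v')+2\theta\beta+4\theta\beta\lambda(v)$. By Lemma~\ref{lem:improve},
\[(F\tilde U)(v)\le U^*(v)+2\theta\beta+4\theta\beta\lambda(v)\le\tilde U(v).\]
Thus $\tilde U$ is a supersolution, and so is $U'$. Moreover $\tilde U\le U^*+\theta\beta(4H+6)\le U^*+\eta/128$.
\end{proof}

\subsection{The Algorithm}

We call $(k,X,C)$ a \emph{state} if $1\le k\le K$, $X$ is a box on an interval $I$, and $C\in\cT_k(I)$. There are at most $K(n+2)^6$ states. Let $\bar V(k,X,C)=V_k(X,C)/|C|$. For a box $Y$ on the interval $C'$, we abbreviate $(k,Y,C')$ by $(k,Y)$. We set $\bar V(0,Y)=0$.

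We define functions $U_0,U_1,\dots$ on the states, always with $U_r(0,Y)=0$. Let $U_0=1$ on all states. Given $U_r$, we make each tree $\cT_k(I)$, for each box $X$ on $I$, into a stopping tree as follows.
\begin{itemize}
\item A block $C'$ of $C$ has weight $|C'|/|C|$, and $\lambda(C)=\lceil\log|C|\rceil$.
\item A short $C$ has one action, with reward $\lis(X[C])/|C|$.
\item A long $C$ has the actions of Definition~\ref{def:action}. The set $S_a$ consists of the continued blocks. The reward is the sum of $\frac{|C'|}{|C|}U_r(k-1,Y)$ over the released boxes $Y$, where $C'$ is the interval of $Y$.
\end{itemize}
Let $F_r$ be the resulting operator. If the rewards were computed from $\bar V$ in place of $U_r$, the value of this tree would be $\bar V(k,X,\cdot)$, by \eqref{eq:rec}.

Put $\eta_{k,r}=128^k(63/64)^r$. Let $T=O(\log(1/\delta))$ be the least integer with $\eta_{K,T}\le\delta/2$. For each round $r\in\{1,\dots,T\}$ and each interval $C$, let $\cW_r(C)$ be a multiset of
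\[N=\bigl\lceil2\beta^{-2}\ln\bigl(40TK(n+2)^6\bigr)\bigr\rceil\]
independent uniform positions in $C$. All states with third coordinate $C$ share this multiset. The functions $U_r$ are defined by Algorithm~\ref{alg:bound}.

\begin{algorithm}[H]
\DontPrintSemicolon
\KwIn{A round $r$ and a triple $(k,X,C)$, where $X$ is a box on $I$}
\KwOut{$U_r(k,X,C)$}
\lIf{$k=0$}{\Return $0$}
\lIf{$r=0$}{\Return $1$}
let $\theta=\eta_{k,r-1}/16$, and write $U$ for $U_{r-1}(k,X,\cdot)$\;
\ForEach{$i\in\cW_r(C)$}{
  let $C=C_0\supset C_1\supset\dots\supset C_j$ be the intervals of $\cT_k(I)$ inside $C$ that contain $i$\;
  $q\gets0$\;
  \For{$l=j$ \textbf{down to} $0$}{
    $\kappa\gets\bigl((F_{r-1}(U-\theta))(C_l)-U(C_l)+\theta\bigr)/\theta$\;
    $q\gets\Psi(\kappa,q)$\;
  }
  record $q$\;
}
let $\hat p$ be the average of the recorded values, rounded to the nearest multiple of $\beta$\;
\Return $\min\{U(C),\ U(C)-\theta\max(0,1-2\hat p)+4\theta\beta(\lambda(C)+1)\}$\;
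\caption{\textbf{UpperBound}. Every value of $U_{r-1}$ is obtained by a recursive call.}
\label{alg:bound}
\end{algorithm}

\begin{lemma}\label{lem:converge}
Fix any samples and grids. With probability at least $19/20$, every state $(k,X,C)$ satisfies
$\bar V(k,X,C)\le U_T(k,X,C)\le\bar V(k,X,C)+\delta/2$.
\end{lemma}

\begin{proof}
Consider round $r$, and condition on the earlier rounds. Let $p$ be defined by \eqref{eq:update} from $F_{r-1}$, $U_{r-1}$ and $\eta=\eta_{k,r-1}$. A uniform position of an interval falls in a given block with probability equal to the weight of that block, and it is then uniform in the block. Since $\Psi$ is affine in $q$, induction from the leaves shows that each recorded value has expectation $p(C)$. The recorded values are independent and lie in $[0,1]$. By Hoeffding's inequality, their average is within $\beta/2$ of $p(C)$ except with probability $2e^{-N\beta^2/2}$. By a union bound, with probability at least $19/20$ we have $|\hat p-p|\le\beta$ at all states in all rounds. Assume this event.

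We show by induction on $r$ that, for all $k\ge1$ and all $X$, the function $U_r(k,X,\cdot)$ is a supersolution for $F_r$ and satisfies
\begin{equation}\label{eq:inv}
\bar V(k,X,\cdot)\le U_r(k,X,\cdot)\le\bar V(k,X,\cdot)+\eta_{k,r}.
\end{equation}
Note that \eqref{eq:inv} is trivial for $k=0$. For $r=0$, both statements hold because weights sum to at most $1$ and $0\le\bar V\le1$.

Assume both statements for $r$. Fix $k$ and $X$, and let $W$ be the value of the tree under $F_r$. By \eqref{eq:inv} at level $k-1$, each released box is overvalued by an amount in $[0,\eta_{k-1,r}]$. The released and continued blocks of an action have total weight at most $1$. So induction from the leaves gives
\[\bar V(k,X,\cdot)\le W\le\bar V(k,X,\cdot)+\eta_{k-1,r}.\]
In particular $U_r(k,X,\cdot)\le W+\eta_{k,r}$, and Lemma~\ref{lem:robust} applies. It shows that $U_{r+1}(k,X,\cdot)$ is a supersolution for $F_r$, and that
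\[
W\le U_{r+1}(k,X,\cdot)\le\bar V(k,X,\cdot)+\eta_{k-1,r}+\tfrac{125}{128}\eta_{k,r}=\bar V(k,X,\cdot)+\eta_{k,r+1}.
\]
Since $U_{r+1}\le U_r$ at level $k-1$, the rewards of $F_{r+1}$ are at most those of $F_r$. Hence $U_{r+1}(k,X,\cdot)$ is also a supersolution for $F_{r+1}$. This completes the induction, and the lemma follows from $\eta_{k,T}\le\delta/2$.
\end{proof}

\begin{lemma}\label{lem:main}
Let $X$ be a box on an interval $I$. With probability at least $4/5$, the number $|I|\cdot U_T(K,X)$ is within $\delta|I|$ of $\lis(X)$. It can be computed in time $(H/\delta)^{O(\log(1/\delta))}$ from a set of positions that depends only on $n$, $\delta$, $I$ and the random choices. This set can be listed within the same time bound.
\end{lemma}

\begin{proof}
The error bound follows from Corollary~\ref{cor:structure} and Lemma~\ref{lem:converge}.

One call to \textbf{UpperBound} evaluates $\kappa$ at no more than $N(H+1)$ intervals. At a short interval, it reads fewer than $b^3$ entries and computes an LIS exactly. At a long interval, there are fewer than $b^2$ blocks, each with at most $m^2+1$ ways to be assigned a range. The value of each such option takes one recursive call. The best action is a maximum weight chain of options, and dynamic programming finds it in time polynomial in $bm$. The spine is needed only at the endpoints of these intervals and their blocks. Each $U_r$ is an integer multiple of $\beta/(16\cdot64^r)$, so all numbers are rationals with $(H/\delta)^{O(1)}$ bits. Thus a call makes $(H/\delta)^{O(1)}$ recursive calls and does $(H/\delta)^{O(1)}$ other work. The recursion has depth $T$, which gives the time bound.

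For nonadaptivity, define the \emph{shape} of a call to be $(r,k,I,C)$. That is, we forget the range of the box. Every recursive call has shape $(r-1,k,I,C')$ or $(r-1,k-1,C',C')$, where $C'$ is one of the intervals $C_l$ or a block of one. These intervals are determined by the shape of the caller, by grid $k$, and by $\cW_r(C)$. The call itself reads only the short intervals $C_l$, the samples of the blocks, and the samples used by the spine at the endpoints. These positions too are determined by the shape and the random choices. So we can expand the tree of shapes without looking at $x$, query all the positions it lists, and then run the recursion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lis}]
Apply Lemma~\ref{lem:main} to the whole array.
\end{proof}

\section{Distance to Monotonicity}\label{sec:dm}

We now derive Theorem~\ref{thm:dm} from Lemma~\ref{lem:main}. Write $D=\dm(x)$ and $\gamma=\tau/88$. Let $X$ be the whole array, and build its spine from separate samples with $\xi=\alpha/H$. Let $S$ be the set of points on the spine, which form an increasing subsequence. Let $\bar S$ be the set of all other points.

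For each interval, we estimate the fraction of its positions that lie in $\bar S$, using $O(\gamma^{-2}\log n)$ fresh uniform positions. With probability at least $19/20$, all these estimates are within $\gamma/48$ of the truth. An interval is \emph{dense} if its estimate is at least $\gamma/16$.

Consider the powers of two $\ell$ with $1\le\ell\le2n/\gamma$, and choose $\sigma$ uniformly modulo the largest of them. A \emph{window} is a nonempty set of the form $(\sigma+j\ell,\sigma+(j+1)\ell]\cap(0,n]$, where $j$ is an integer. Any two windows are nested or disjoint. The maximal dense windows are called \emph{zones}. Put
\[\tilde D=\sum_{\text{zones }Z}\bigl(|Z|-\lis(X[Z])\bigr).\]

\begin{lemma}\label{lem:zones}
Suppose the samples of the spine and the density estimates are accurate. Then $|\bar S|\le2D+2\alpha n$, and the zones have total length at most $24|\bar S|/\gamma$. Moreover $\tilde D\ge D$, and $\E_\sigma\tilde D\le D+\gamma|\bar S|$.
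\end{lemma}

\begin{proof}
For each $v$, an increasing subsequence misses all of $\Hi_v$ or all of $\Lo_v$. By Lemma~\ref{lem:balance},
\[D\ge\sum_v\min(|\Hi_v|,|\Lo_v|)\ge|\bar S|/2-\alpha n.\]
The zones are disjoint, and at least a $\gamma/24$ fraction of each lies in $\bar S$. This bounds their total length.

A point of $\bar S$ is itself a dense window, so all points outside the zones belong to $S$. These points, together with a longest increasing subsequence of each $X[Z]$, form an increasing subsequence of length $n-\tilde D$. Hence $\tilde D\ge D$.

For the last bound, fix a longest increasing subsequence $\pi$. A \emph{gap} is a maximal interval containing no point of $\pi\cap S$. For a gap $G$, replacing $\pi\cap G$ by $S\cap G$ leaves the subsequence increasing. Therefore $|\bar S\cap G|\ge|\pi\cap G|\ge|S\cap G|$, and so $|\bar S\cap G|\ge|G|/2$.

Let $G^+$ be $G$ together with the at most two positions adjacent to it, so that $|G^+|\le3|G|$. Take the power of two $\ell$ with $|G^+|/\gamma\le\ell<2|G^+|/\gamma$. With probability at least $1-\gamma$, the set $G^+$ lies inside one window of this scale. That window has length at most $6|G|/\gamma$, so at least a $\gamma/12$ fraction of it lies in $\bar S$. It is therefore dense, and $G^+$ lies in a zone $Z$. The positions adjacent to $G$ belong to $\pi\cap S$, so in this case all points of $\pi\cap G$ lie in $X[Z]$.

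Delete from $\pi$ the points of every gap $G$ for which $G^+$ lies in no zone. In expectation we delete at most $\gamma|\bar S|$ points. Every remaining point is either outside the zones, or belongs to the box $X[Z]$ of its zone. So at most $n-\tilde D$ points remain, which proves the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dm}]
For each window $Z$, let $\hat L(Z)$ be the median of $O(\log n)$ independent runs of the algorithm of Lemma~\ref{lem:main} on $X[Z]$ with $\delta=\gamma^2$, truncated to $[0,|Z|]$. With probability at least $19/20$, every $\hat L(Z)$ is within $\gamma^2|Z|$ of $\lis(X[Z])$. Define $\phi(i)=1-\hat L(Z)/|Z|$ if $i$ lies in a zone $Z$, and $\phi(i)=0$ otherwise. The algorithm evaluates $\phi$ at $O(\alpha^{-2})$ uniform positions and outputs $n$ times the average. With probability at least $19/20$, the output is within $\alpha n/2$ of $\sum_i\phi(i)$.

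By Lemma~\ref{lem:zones}, the sum $\sum_i\phi(i)$ is within $24\gamma|\bar S|$ of $\tilde D$. By the same lemma and Markov's inequality, $0\le\tilde D-D\le20\gamma|\bar S|$ with probability at least $19/20$. We have now used five events, counting the two hypotheses of Lemma~\ref{lem:zones}, and each fails with probability at most $1/20$. If none fails, the error is at most
\[
44\gamma|\bar S|+\frac{\alpha n}2\le\tau D+\tau\alpha n+\frac{\alpha n}2\le\tau D+\alpha n.
\]

To evaluate $\phi(i)$, we process all $O(\log(n/\gamma))$ windows that contain $i$. For each of them we compute the density estimate, the spine at its endpoints, and $\hat L$. Testing whether a position lies in $S$ takes one query and two spine values, at cost $(H/\alpha)^{O(1)}$. The positions needed for the spine do not depend on $x$. By Lemma~\ref{lem:main}, the positions needed for $\hat L(Z)$ depend neither on $x$ nor on the range of $X[Z]$. So the algorithm is nonadaptive, and its total cost is $\alpha^{-O(1)}(H/\tau)^{O(\log(1/\tau))}$.
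\end{proof}

\section{Discussion and Open Problems}\label{sec:disc}

We have shown that a recursion over a few candidate breakpoints can be evaluated from a fixed sample of polylogarithmic size, and that the resulting exponent is optimal up to a constant factor. Three questions remain.

\begin{enumerate}
\item What is the constant in the exponent of Corollary~\ref{cor:tight}? For the related problem of finding a monotone subsequence of length $k$, the nonadaptive exponent is exactly $\lfloor\log k\rfloor$ \cite{BCLW19}.
\item Our matching bounds are for constant $\delta$. Theorem~\ref{thm:lis} carries an extra factor $(1/\delta)^{O(\log(1/\delta))}$, which dominates once $\delta$ is much smaller than any inverse power of $\log n$. It arises because each round examines $\mathsf{poly}(1/\delta)$ blocks together. Can this factor be made polynomial in $1/\delta$ while the exponent of $\log n$ stays $O(\log(1/\delta))$?
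\item How many rounds of adaptivity are needed to make the exponent of $\log n$ independent of $\delta$, as it is in \cite{SS17}?
\end{enumerate}

\end{document}
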